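\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\bCH}{\overline{\operatorname{CH}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dlog}{d\log}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\YY}{\mathcal Y}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Indivisibility of tautological cycles on Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $J$ be the Jacobian of a very general complex curve of genus $g\ge n(n+1)/2$. We prove that for every prime $\ell$ the tautological classes $p_1,p_2,\ldots$ satisfy no relation of degree $\le n$ in the $\ell$-adic completion of the Chow ring of $J$. In larger genus we show that the products of modified diagonals are linearly independent modulo every prime. The obstruction to divisibility comes from the direct summand theorem.
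\end{abstract}
\maketitle

\section*{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\ge 2$, embedded into its Jacobian $J$ by means of a point $x_0$. Let $[C]=\sum_s[C]_s$ be the Beauville decomposition \cite{B1}, so that $[k]_*[C]=\sum_s k^{s+2}[C]_s$, and let $S$ be the Fourier transform. Polishchuk \cite{P2} proved that the tautological subring of $\CH(J)_\Q$ is generated by the classes
$$p_n=S([C]_{n-1})\in\CH^n(J)_\Q,\qquad n\ge1,$$
together with certain algebraically trivial classes $q_1,q_2,\ldots$. In \cite{P1} he conjectured a complete list of relations between the $p_n$ modulo algebraic equivalence for a generic curve. The difficulty with such a conjecture is to show that a cycle is nontrivial. For the individual classes $p_n$ this was done by Ceresa \cite{Ce} ($n=2$), Fakhruddin \cite{Fa} ($n=3$, $g\ge 11$) and Voisin \cite{V} ($g\ge n(n+1)/2$), who built on the work of Ikeda \cite{I}.

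Algebraically trivial cycles form a divisible group. Hence, a stronger form of nontriviality for a cycle is that it cannot be divided by arbitrarily high powers of a prime $\ell$. Invariants with values in a vector space over $\Q$, such as those of \cite{Fa,V}, say nothing about this. The first indivisible homologically trivial cycles were found by Bloch and Esnault \cite{BE}. Their method was developed in \cite{Sch,RS,T,D,Sca}; in particular, Totaro \cite{T} treated the Ceresa cycle for all $\ell$. This method uses the Abel--Jacobi map, which vanishes on $p_n$ for $n\ge 3$. In this paper we construct a different obstruction, which applies to all the classes $p_n$ and to their products.

For a smooth projective variety $V$ we denote by $\bCH(V)$ the Chow ring modulo torsion, and we set
$$\CH(V)_\ell=\bigl(\varprojlim_r \bCH(V)/\ell^r\bigr)\otimes\Q .$$
The homomorphism $\CH(V)_\Q\to\CH(V)_\ell$ kills the algebraically trivial classes. An element of $\bCH(V)$ is in its kernel exactly when it is divisible by all powers of $\ell$.

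\begin{thm}\label{main}
Let $\ell$ be any prime.

\noindent
(i) If $C$ is a very general curve of genus $g\ge n(n+1)/2$, then the monomials $p_{n_1}\cdots p_{n_m}$ with $n_1+\ldots+n_m\le n$ are linearly independent over $\Q_\ell$ in $\CH(J)_\ell$.

\noindent
(ii) If $C$ is a very general plane curve of degree $d\ge4$, then $p_n\neq0$ in $\CH(J)_\ell$ if and only if $n\le d-2$.
\end{thm}

Since every tautological class is a polynomial in the $p_i$ modulo the $q_i$, part (i) has the following consequence.

\begin{cor}
Let $C$ be very general of genus $g\ge n(n+1)/2$, and let $a$ be a tautological class of codimension $\le n$. Then the following are equivalent: $a$ vanishes in $\CH(J)_\ell$ for some $\ell$; $a$ is algebraically trivial; $a$ belongs to the ideal $(q_1,q_2,\ldots)$ of the tautological ring.
\end{cor}

The definition of $p_n$ involves denominators. The modified diagonals (see \cite{GS}) are integral counterparts of these classes, and for them we determine the divisibility exactly. For a finite set $I$ put
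$$\Gamma_I=\sum_{\emptyset\ne I'\subset I}(-1)^{|I\setminus I'|}[\Delta_{I'}]\in\CH_1(C^I),$$
where $\Delta_{I'}$ is the curve on which the coordinates in $I'$ are equal to each other and the remaining ones are equal to $x_0$. For a partition $\pi$ of the set $\{1,\ldots,n\}$ let $\Gamma_\pi\in\CH(C^n)$ be the exterior product of the $\Gamma_I$ over the blocks $I$ of $\pi$.

\begin{thm}\label{diag}
Let $C$ be a very general curve of genus $g\ge(2n+1)^n$, and let $\ell$ be any prime. Then the cycles $\Gamma_\pi$, where $\pi$ runs over the partitions with no one-element block, are linearly independent in $\bCH(C^n)/\ell$. The same is true for their images in $\bCH(J^n)/\ell$.
\end{thm}

Here is the idea of the proofs. A cycle on the generic fiber of a family transforms holomorphic forms of top degree by taking traces, and this operation preserves $\ell$-adic integrality. To divide the cycle by $\ell$ one may have to pass to an arbitrary finite cover of the base. We use families carrying a form which, on every such cover, is the trace of an integral form. This property is deduced from the direct summand theorem of Andr\'e \cite{A}, in the derived form proved by Bhatt \cite{Bh}.

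\medskip\noindent
{\bf Remarks.} 1. We do not prove the whole conjecture of \cite{P1}. Theorem \ref{main}(i) establishes a stronger statement than the conjecture, but only in codimensions up to about $\sqrt{2g}$.

\noindent
2. The quadratic bound in Theorem \ref{main}(i), as well as part (ii), depends on a result of \cite{BMP2}, quoted below as Theorem \ref{test}. Theorem \ref{diag} does not use it, and neither does Theorem \ref{main}(i) for $g\ge n(2n+3)^n$.

\medskip\noindent
{\it Notation}. A curve is very general in its family if it lies on no proper closed subvariety of the parameter space defined over $\overline\Q$. The prime $\ell$ is fixed, $E$ denotes a finite extension of $\Q_\ell$, and $\OO$ is its ring of integers. For a finitely generated field $F$ over $E$ we write $\Omega^n_F=\Omega^n_{F/E}$. A {\it valuation} $v$ of $F$ is written multiplicatively, may have any rank, and is always assumed to satisfy $\OO\subset\OO_v$; it may be trivial on $E$. A differential form, absolute or relative, is {\it logarithmic at} $v$ if it is an $\OO_v$-linear combination of forms $\dlog f_1\wedge\ldots\wedge\dlog f_n$.

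\section{Preliminaries}\label{prelim}

Let $V$ be a smooth projective variety over an algebraically closed field. By a {\it functional} we mean a homomorphism $\CH(V)\to\Z_\ell$. A functional kills torsion and algebraically trivial cycles, and it extends to a $\Q_\ell$-linear form on $\CH(V)_\ell$. Any correspondence with rational coefficients acts on the groups $\CH(V)_\ell$. In particular, $S$ is an automorphism of $\CH(J)_\ell$. Recall also that it takes Pontryagin products to intersection products (see \cite{B2}).

Let $Y_1,\ldots,Y_m$ be smooth projective pointed curves of positive genus over an algebraically closed field of characteristic zero, and let $A=\prod_a J(Y_a)$. We say that $C$ {\it specializes to} $(Y_1,\ldots,Y_m)$ if there are homomorphisms
$$\operatorname{sp}:\CH_i(J^n)\to\CH_i(A^n)\qquad(i\ge0,\ n\ge1)$$
that commute with exterior products and with push-forwards by integer matrices, and such that $\operatorname{sp}[C]$ is algebraically equivalent to $\sum_a[Y_a]$. This holds if $C$ is very general of genus $g\ge\sum_a g(Y_a)$. Indeed, one joins the $Y_a$ and some elliptic curves into a curve of compact type and genus $g$, applies the specialization map \cite[\S20.3]{Fu} to the powers of the universal Jacobian, and then projects away the extra elliptic factors. In the same way a very general plane curve specializes to any smooth plane curve of the same degree.

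We need two standard facts on traces of forms. The first goes back to Mumford \cite{M}: if $\gamma$ is a regular $n$-form on a smooth projective $E$-variety $\YY$, then for every finitely generated field $F/E$ the map $P\mapsto\Tr_{F(P)/F}(P^*\gamma)$ on closed points induces a homomorphism
\begin{equation}\label{mumford}
\CH_0(\YY_F)\to\Omega^n_F.
\end{equation}
The second concerns integrality.

\begin{lem}\label{tracelem}
Let $R$ be a one-dimensional semilocal domain, obtained by localizing a smooth $\OO$-algebra of relative dimension $n$ at generic points of its special fiber. Let $F$ be a finite extension of its fraction field. If $\gamma\in\Omega^n_F$ is logarithmic at all the discrete valuations of $F$ lying over the maximal ideals of $R$, then $\Tr\gamma\in\Omega^n_{R/\OO}$.
\end{lem}

\begin{proof}
Let $T$ be the integral closure of $R$ in $F$, and let $\varpi$ be a uniformizer of $\OO$. At a maximal ideal of $T$ with uniformizer $t$ we can write $\gamma=\gamma_1+\dlog t\wedge\gamma_2$, where $\gamma_1,\gamma_2$ are K\"ahler forms of the local ring. Since $t$ divides $\varpi$, the form $\varpi\gamma$ comes from $\Omega^n_{T/\OO}$.

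Both $R$ and $T$ are regular, so locally $T$ is a complete intersection $R[y_1,\ldots,y_r]/(G_1,\ldots,G_r)$. Hence, a form coming from $\Omega^n_{T/\OO}$ is the product of a generator of $\Omega^n_{R/\OO}$ with an element of $\det(\partial G_i/\partial y_j)^{-1}T$. This determinant generates the different (see \cite[\S10]{Ku}). Therefore, $\varpi\Tr\gamma\in\Omega^n_{R/\OO}$.

The same argument applies after a ramified quadratic extension of $E$. It shows that $\Tr\gamma$ has order $\ge-1/2$ at each maximal ideal of $R$. This order is an integer, so it is nonnegative.
\end{proof}

Finally, we state the two results from commutative algebra on which the paper rests. An alteration is a proper surjective generically finite morphism of integral schemes. We call it regular if its source is regular.

\begin{thm}[{\cite[Thm.~1.2]{Bh}}]\label{bhatt}
If $R$ is a regular noetherian ring and $V\to\Spec R$ is proper and surjective, then $R\to R\Gamma(V,\OO_V)$ splits in the derived category of $R$-modules.
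\end{thm}

\begin{thm}[\cite{BMP2}]\label{test}
Let $V$ be a normal integral affine scheme, flat and of finite type over $\OO$. Let $\phi$ be a regular form of top degree on a resolution of singularities of $V_E$. Then there is $c\ge0$ such that $\ell^c\phi\in\Tr H^0(V',\omega_{V'/\OO})$ for every regular alteration $V'\to V$.
\end{thm}

In the language of \cite{BMP2}, the test module of $V$ is contained in all these images of traces, and it becomes the multiplier module after inverting $\ell$.

\section{Universal traces and functionals}\label{func}

Let $\BB$ be a normal integral scheme, flat and projective over $\OO$ of relative dimension $s$, with function field $K$. Let $\NN$ be an ample line bundle on $\BB$, given as a subsheaf of $K$. We denote by $\widetilde B$ a resolution of singularities of $\BB_E$.

We say that $\phi\in\Omega^s_K$ is a {\it universal trace} if for every regular alteration $\mu:\BB'\to\BB$ it is the trace of a global section of $\omega_{\BB'/\OO}\otimes\mu^*\NN$. Modules of such sections were studied in \cite{BMP1} for the purposes of birational geometry.

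\begin{lem}\label{univ}
(i) Let $\BB=(\PP^1_\OO)^s$ with coordinates $\tau_i$, and let $\NN=\OO_\BB(\partial)$, where $\partial$ is the toric boundary. Then $\dlog\tau_1\wedge\ldots\wedge\dlog\tau_s$ is a universal trace.

\noindent
(ii) For any $(\BB,\NN)$ and any $\phi\in H^0(\widetilde B,\omega_{\widetilde B}\otimes\NN)$, some multiple $\ell^c\phi$ is a universal trace.
\end{lem}

\begin{proof}
(i) Let $U=(\A^2\setminus0)^s\subset\A^{2s}_\OO$, and let $q:U\to\BB$ be the natural $\mathbb G_m^s$-torsor. The closure of $U\times_\BB\BB'$ in $\A^{2s}\times\BB'$ is proper and surjective over $\A^{2s}$. Applying Theorem \ref{bhatt} and restricting to $U$, we get a splitting of $\OO_U\to q^*R\mu_*\OO_{\BB'}$. By adjunction this gives a map $R\mu_*\OO_{\BB'}\to q_*\OO_U$. Its composition with the projection onto the invariants splits $\OO_\BB\to R\mu_*\OO_{\BB'}$.

By duality the splitting is a global section of $\omega_{\BB'/\OO}\otimes\mu^*\omega_{\BB/\OO}^{-1}$. At the generic point it is a function $h$ with $\Tr h=1$. Since our form $\phi$ generates $\omega_{\BB/\OO}\otimes\NN$, the section $h\phi$ has the required property.

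(ii) Let $V=\Spec\bigoplus_{i\ge0}H^0(\BB,\NN^i)$. The total space $V'$ of $\mu^*\NN^{-1}$ is a regular alteration of $V$, and
$$H^0(V',\omega_{V'/\OO})=\bigoplus_{i\ge1}H^0(\BB',\omega_{\BB'/\OO}\otimes\mu^*\NN^i).$$
In the same way $\phi$ defines a regular top form of weight $1$ on the total space of $\NN^{-1}$ over $\widetilde B$, which is a resolution of $V_E$. The trace respects the grading, so the assertion follows from Theorem \ref{test}.
\end{proof}

Now let $Y$ be a smooth projective geometrically connected $K$-variety of dimension $m$. We call a form $\beta\in H^0(Y,\Omega^m_{Y/K})$ {\it $\NN$-logarithmic} if for every valuation $v$ of $K(Y)$ the form $e\beta$ is logarithmic at $v$, where $e\in K$ generates $\NN$ at the center of $v$ on $\BB$. For $\phi\in\Omega^s_K$ the product $\gamma=\phi\wedge\beta$ is a well-defined element of $\Omega^n_{K(Y)}$, where $n=s+m$.

Let $X$ be an $n$-dimensional $E$-variety with a smooth $E$-point. For an $m$-dimensional subvariety $W\subset Y\times_E X$ that dominates both $Y$ and $X$ we set
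$$W_*\gamma=\Tr_{K(W)/E(X)}\gamma\in\Omega^n_{E(X)}.$$
For the other subvarieties we set $W_*\gamma=0$, and we extend this to cycles by linearity. By N\'eron's smoothening \cite[\S3.1]{BLR}, $X$ is birational to the generic fiber of a smooth $\OO$-scheme with nonempty special fiber. Let us fix such a scheme, and let $R\subset E(X)$ be its local ring at a generic point of the special fiber.

\begin{thm}\label{functhm}
Assume that $\phi\ne0$ is a universal trace and that $\beta$ is $\NN$-logarithmic. Then $Z_*\gamma\in\Omega^n_{R/\OO}$ for every $m$-cycle $Z$ on $Y\times_EX$. Moreover, for every homomorphism $\lambda:\Omega^n_{R/\OO}\to\Z_\ell$ there is a homomorphism
$$\rho:\CH_m(Y_{\overline K}\times_EX)\to\Z_\ell$$
such that $\rho(Z)=\lambda(Z_*\gamma)$ for all cycles $Z$ defined over $K$.
\end{thm}

\begin{proof}
We first construct such a homomorphism over a finite extension $K'$ of $K$. By de Jong's theorem \cite[Thm.~6.5]{dJ}, after enlarging $K'$ we can assume that it is the function field of an alteration $\mu:\BB'\to\BB$, where $\BB'$ is projective and strictly semistable over the ring of integers $\OO'$ of a finite extension $E'/E$. Choose a section $\phi'$ of $\omega_{\BB'/\OO}\otimes\mu^*\NN$ with trace $\phi$, and set $\gamma'=\phi'\wedge\beta$. Thus, $\gamma'=h\gamma$ with $h\in K'$ and $\Tr_{K'/K}h=1$. For a valuation $v$ of $K'(Y)$ we write
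\begin{equation}\label{factor}
\gamma'=(\phi'/e)\wedge(e\beta),
\end{equation}
where $e$ generates $\NN$ at the center of $v$.

\smallskip\noindent
{\it Step 1: $\gamma'$ is regular.} Let $\YY'$ be a smooth projective variety with a morphism to $\BB'_E$ whose generic fiber is $Y_{K'}$. The form $\gamma'$ has no poles along the divisors dominating the base, since $\beta$ is regular. Let $v$ be the valuation of any other prime divisor of $\YY'$. Its center on $\BB'_E$ is a proper subvariety. Near the generic point of this center, $\phi'/e$ is a regular multiple of $db_1\wedge\ldots\wedge db_s$, where the $b_i$ are regular functions and $b_1$ vanishes on the center. Since $db_i=b_i\dlog b_i$, formula \eqref{factor} shows that $\gamma'$ is the product of $b_1$ with a form that is logarithmic at $v$. Hence, $\gamma'$ is regular on $\YY'$.

\smallskip\noindent
{\it Step 2: rational equivalence.} For an $m$-cycle $Z$ on $Y_{K'}\times_EX$ define $Z_*\gamma'\in\Omega^n_{E(X)}$ as above. Equivalently, take the closure of $Z$ in $\YY'\times_EX$, restrict it to the generic point of $X$, and apply \eqref{mumford}. Subvarieties that do not dominate $\YY'$ contribute zero, because $\gamma'$ has top degree. If $Z$ is rationally trivial, then its closure is rationally equivalent to a combination of such subvarieties. So $Z_*\gamma'$ depends only on the class of $Z$. If $Z$ is defined over $K$, then $Z_*\gamma'=Z_*\gamma$, since $\Tr h=1$.

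\smallskip\noindent
{\it Step 3: integrality.} Let $\epsilon$ generate the different of $E'/E$, so that $\omega_{\BB'/\OO}=\epsilon^{-1}\omega_{\BB'/\OO'}$. As $\BB'$ is strictly semistable, $\omega_{\BB'/\OO'}$ is locally generated by a wedge product of differentials and logarithmic differentials of regular functions. Therefore, by \eqref{factor}, the form $\epsilon\gamma'$ is logarithmic at every valuation of $K'(Y)$, and hence at every valuation of any finite extension of this field. Let $W$ be an $m$-dimensional subvariety dominating $Y_{K'}$ and $X$. Lemma \ref{tracelem}, applied to $R\otimes_\OO\OO'$, gives
$$\Tr_{K'(W)/E'(X)}\gamma'\in\Omega^n_{R/\OO}\otimes_\OO\epsilon^{-1}\OO'.$$
Since $\Tr_{E'/E}(\epsilon^{-1}\OO')\subset\OO$, it follows that $W_*\gamma'\in\Omega^n_{R/\OO}$. Thus, $Z\mapsto\lambda(Z_*\gamma')$ is the required homomorphism over $K'$.

\smallskip\noindent
{\it Step 4: passage to $\overline K$.} The space of all maps $\CH_m(Y_{\overline K}\times_EX)\to\Z_\ell$ is compact. Each of the conditions $\rho(a+b)=\rho(a)+\rho(b)$ and $\rho(Z)=\lambda(Z_*\gamma)$ defines a closed subset. Finitely many of them involve only finitely many cycles and rational equivalences, which are defined over some $K'$, so they can be satisfied simultaneously. Hence, so can all of them.
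\end{proof}

Note that $\Omega^n_{R/\OO}\simeq R$ is torsion free and $\ell$-adically separated. The saturation of the $\Z_\ell$-submodule generated by a nonzero element is isomorphic to $\Z_\ell$, and it is a direct summand because $\Z_\ell$ is pure-injective. Therefore, $\lambda$ can be chosen to be nonzero on a given nonzero element, and to be equal to $1$ on a given generator of the $R$-module $\Omega^n_{R/\OO}$.

\section{Two families of curves}\label{fam}

By a {\it test curve of order} $n\ge1$ we mean the following data:

\begin{itemize}
\item a pair $(\BB,\NN)$ as in section \ref{func}, with $s=n-1$ and $E$ algebraically closed in $K$, and a section $\phi\in H^0(\widetilde B,\omega_{\widetilde B}\otimes\NN)$;
\item a smooth projective geometrically connected curve $Y$ over $K$, with a point $o\in Y(K)$ and an $\NN$-logarithmic regular $1$-form $\beta$;
\item a projective $E$-variety $X$ of dimension $n$ with a smooth $E$-point, and a morphism of $E$-schemes $u:Y^n\to X$, where the power is taken over $K$.
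\end{itemize}
These data should satisfy two conditions:

\smallskip\noindent
(a) none of the divisors $\{x_i=o\}\subset Y^n$ dominates $X$;

\noindent
(b) the restriction $\delta:Y\to X$ of $u$ to the small diagonal is dominant, and $\Tr_{K(Y)/E(X)}(\phi\wedge\beta)\ne0$.

\begin{prop}\label{toric}
For every $n\ge1$ there is a test curve of order $n$ and genus at most $n(2n+3)^n$, with $E=\Q_\ell$ and with $(\BB,\NN,\phi)$ as in Lemma \ref{univ}(i). The trace in (b) generates the canonical sheaf of a smooth $\Z_\ell$-model of an open subset of $X$, whose special fiber is nonempty.
\end{prop}

\begin{proof}
Choose $N\in\{2n+1,2n+3\}$ prime to $\ell$. Let $F$ be the smooth projective curve given by $w^N=(z-1)^2/z$, and let $X=F^n$, with coordinates $(z_i,w_i)$. Put
$$t_i=z_n/z_i\quad(i<n),\qquad K=E(\tau_1,\ldots,\tau_{n-1}),\quad\text{where }\tau_i^{nN}=t_i.$$
Let $Y$ be the curve over $K$ with function field $E(X)\otimes_{E(t_1,\ldots,t_{n-1})}K$. It is a Kummer cover of degree $N^n$ of the $z_n$-line, branched over $n+2$ points, which gives the bound for the genus. It is geometrically connected, since $N$ is odd and each of the functions $(z_i-1)^2/z_i$ has a double zero at a point where the others are invertible.

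Let $u$ be the product of the $n$ maps $(z_i,w_i):Y\to F$. Let $o$ be the point over $z_n=0$ at which $w_i/w_n=\tau_i^n$ for $i<n$. All the $z_i$ vanish at $o$, so (a) holds. The form
$$\beta=\frac{\dlog z_n}{w_1\cdots w_n}$$
is regular on $Y$. Indeed, $1/w_i$ vanishes over $0$ and $\infty$, while over $z_i=1$ the function $w_i$ has order $2$ and $dz_n$ has order $N-1\ge2$. The trace of $\dlog\tau_1\wedge\ldots\wedge\dlog\tau_{n-1}\wedge\beta$ is equal to
$$\dlog t_1\wedge\ldots\wedge\dlog t_{n-1}\wedge\beta=\pm\frac{\dlog z_1\wedge\ldots\wedge\dlog z_n}{w_1\cdots w_n}.$$
The equations of $X$, with all the $z_i(z_i-1)$ inverted, define a scheme \'etale over $\A^n_{\Z_\ell}$, and this form generates its canonical sheaf.

It remains to check that $\beta$ is $\NN$-logarithmic. Fix a valuation and put $\|z\|=\max(|z|,|z|^{-1})$ and $r_i=\min(1,|z_i-1|)$. Then $|w_i|^N=r_i^2\|z_i\|$. Let $r=r_j$ be the smallest of the $r_i$. If $r<1$, then as relative forms
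$$\dlog z_n=\dlog z_j=\frac{z_j-1}{z_j}\dlog(z_j-1).$$
So in all cases $\beta=\psi\dlog f$ for some $f$, where
$$|\psi|^N\le r^{N-2n}\prod_i\|z_i\|^{-1}\le\prod_i\|z_i\|^{-1}.$$
On the other hand, a local generator $e$ of $\NN$ satisfies
$$|e|^{nN}=\prod_{i<n}\|t_i\|\le\Bigl(\prod_i\|z_i\|\Bigr)^n.$$
Hence, $|e\psi|\le1$.
\end{proof}

The second family is the one used by Ikeda \cite{I} and Voisin \cite{V}. The map $u$ below is the classical link between powers of a cyclic cover of $\PP^1$ and Fermat varieties (cf.\ \cite{Te}).

\begin{prop}\label{plane}
For every $n\ge1$ and every sufficiently large $E$ there is a test curve of order $n$ in which $Y$ is a smooth plane curve of degree $d=n+2$.
\end{prop}

\begin{proof}
Let $(a_1,a_2,a_3)=(0,1,-1)$, and let $a_4,\ldots,a_d$ be independent variables, viewed as coordinates on the moduli space $M_{0,d}$ of $d$ distinct points on $\PP^1$. Let $K$ be obtained from $E(a_4,\ldots,a_d)$ by adjoining the $d$-th roots of all the $a_i-a_j$. For large $E$ the field $E$ is algebraically closed in $K$. Put
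$$P(x)=\prod_j(x-a_j),\qquad D=\prod_jP'(a_j),$$
and fix a root $D^{1/d}\in K$. Let $Y$ be the plane curve $y^d=P(x)$ with the point $o=(a_1,0)$, and let
$$\beta=\frac{dx}{y^2},\qquad\phi=\frac{da_4\wedge\ldots\wedge da_d}{D^{1/d}}.$$
The form $\beta$ is regular, since $d\ge3$.

For every $d$-cycle $\sigma\in S_d$ choose $e_\sigma\in K$ with $e_\sigma^d=\prod_j(a_j-a_{\sigma(j)})$. Reversing a segment of the cycle multiplies $e_\sigma^d$ by a cross-ratio, up to sign, and all cross-ratios arise in this way. Hence, $K$ is finite over the field generated by the ratios of the $e_\sigma$. Let $\BB$ be the normalization in $K$ of the closure of the point $(e_\sigma)_\sigma$ in projective space over $\OO$. The $e_\sigma$ generate an ample line bundle $\NN\subset K$.

\smallskip\noindent
{\it The form $\beta$ is $\NN$-logarithmic.} We have
$$\dlog\frac{x-a_i}{x-a_j}=c_{ij}\,dx,\qquad\text{where }c_{ij}=\frac{a_i-a_j}{(x-a_i)(x-a_j)},$$
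and $(e_\sigma/y^2)^d=\prod_jc_{j,\sigma(j)}$. So for every valuation and every $\sigma$ there is $j$ with $|e_\sigma/y^2|\le|c_{j,\sigma(j)}|$. Thus, all the forms $e_\sigma\beta$ are logarithmic.

\smallskip\noindent
{\it The form $\phi$ is a section of $\omega_{\widetilde B}\otimes\NN$.} Put $\phi_\sigma=da_4\wedge\ldots\wedge da_d/e_\sigma^d$. Up to a constant, this is the regular form on $M_{0,d}$ induced by the $\mathrm{PGL}_2$-invariant form $da_1\wedge\ldots\wedge da_d/\prod_j(a_j-a_{\sigma(j)})$. If we place three $\sigma$-consecutive points at $1,\infty,0$, it becomes
$$\frac{db_1\wedge\ldots\wedge db_{n-1}}{b_1(b_2-b_1)\cdots(1-b_{n-1})}.$$
This is, up to sign, the wedge product of the logarithmic differentials of the ratios of the linear factors in the denominator. So $\phi_\sigma$ has at most simple poles on $\widetilde B$.

Consider the valuation of a prime divisor on $\widetilde B$. Let $e_\sigma$ and $e$ be elements of our collection with the smallest and the largest value. Then $e$ generates $\NN$ along this divisor, and
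$$\phi/e=\psi\phi_\sigma,\qquad\text{where }\psi=\frac{e_\sigma^d}{D^{1/d}e}.$$
A given pair of indices is adjacent in a fraction $2/(d-1)$ of all $d$-cycles. Hence, the geometric mean $\nu$ of the values of our collection satisfies $\nu^{d-1}=|D^{1/d}|$. If these values are not all equal, then $|\psi|<1$, so $\phi/e$ has no pole. If they are all equal, then $|\psi|=1$ and all cross-ratios are units. In this case the valuation has a center on $M_{0,d}$, so again there is no pole.

\smallskip\noindent
{\it The map $u$.} Let $X\subset\PP^d$ be given by
$$u_1+\ldots+u_d=0,\qquad w^d=u_1\cdots u_d.$$
It is a geometrically integral cyclic cover of $\PP^n$, and it has a smooth $E$-point for large $E$. Define $u:Y^n\to X$ by
$$u_j=\frac{\prod_{i=1}^n(x_i-a_j)}{P'(a_j)},\qquad w=\frac{y_1\cdots y_n}{D^{1/d}}.$$
The equation $\sum_ju_j=0$ follows from Lagrange interpolation, as $n=d-2$. After homogenization at most $n$ of the $u_j$ vanish at any point, so $u$ is a morphism. Condition (a) holds, since $u_1=0$ for $x_i=o$.

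Let $\vol_u$ be the standard generator of $\omega_{\PP^n}(n+1)$, and let $\alpha=\vol_u/w^{d-1}\in\Omega^n_{E(X)}$. To prove (b) it suffices to show that $\delta$ is dominant and that $\delta^*\alpha$ is a nonzero constant multiple of $\phi\wedge\beta$. We compare the $d$-th tensor powers of these forms, which descend to $M_{0,d+1}$. Namely, $(\phi\wedge\beta)^d$ is induced, up to a constant, by the $\mathrm{PGL}_2$-invariant tensor
$$\frac{(da_1\wedge\ldots\wedge da_d\wedge dx)^d}{D\,P(x)^2},$$
and the point of $\PP^n$ with coordinates $u_j=(x-a_j)^n/P'(a_j)$ is invariant as well. So we can compute in the slice $x=\infty$, $\sum_ja_j=0$, where $(a_j)$ is taken up to scaling. There $(\phi\wedge\beta)^d$ is a constant multiple of $\vol_a^d/D$, and $u_j=1/P'(a_j)$ is the residue of $dz/P(z)$ at $a_j$.

The map $(a_j)\mapsto(u_j)$ between the hyperplanes $\sum a_j=0$ and $\sum u_j=0$ is \'etale on $D\ne0$. Indeed, suppose that a first order variation $Q$ of $P$, where $\deg Q\le d-2$, does not change the residues. Then $Q\,dz/P^2$ is the differential of a rational function with at most $d$ simple poles that vanishes at $\infty$ to order $\ge d+1$. Hence, $Q=0$. The Jacobian determinant of our map is thus invertible on $D\ne0$, symmetric, and homogeneous of degree $-d(d-1)$. So it is a nonzero constant multiple of $1/D$. Since $\prod_ju_j=1/D$, we get, up to nonzero constants,
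$$\delta^*\alpha^d=\frac{\vol_u^d}{(u_1\cdots u_d)^{d-1}}=\frac{\vol_a^d}{D},$$
as required.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{diag}}

Let $Y_1,\ldots,Y_m$ be test curves of orders $n_1,\ldots,n_m$ over the same field $E$. We mark the data attached to $Y_a$ by the index $a$. Let $\BB$ be the normalization of $\prod_a\BB_a$, and let $K$ be its function field. We view all the $Y_a$ as curves over $K$ or over $\overline K$. Put $M=\sum_a(n_a+1)$ and fix a partition of $\{1,\ldots,M\}$ into blocks $I_a$ of size $n_a+1$. An integer $M\times m$ matrix $k=(k_{ij})$ defines a homomorphism $J^m\to J^M$, and hence a cycle $k_*[C^m]$.

\begin{prop}\label{formula}
Assume that $C$ specializes to $(Y_1,\ldots,Y_m)$. Then there are a functional $\rho:\CH_m(J^M)\to\Z_\ell$ and a constant $c\ne0$ such that for all $k$
\begin{equation}\label{keyeq}
\rho(k_*[C^m])=c\sum_{\sigma\in S_m}\prod_{a=1}^m\prod_{i\in I_a}k_{i,\sigma(a)}.
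\end{equation}
If all the $Y_a$ are given by Proposition \ref{toric}, then one can take $c=1$.
\end{prop}

\begin{proof}
Let $Y=\prod_aY_a$ and $X=\prod_aX_a$, and let $\NN$, $\phi$, $\beta$ be the exterior products of the $\NN_a$, $\phi_a$, $\beta_a$. Then $\beta$ is $\NN$-logarithmic. By Lemma \ref{univ}(ii) we can rescale $\phi$ so that it becomes a universal trace. For the curves of Proposition \ref{toric} we use Lemma \ref{univ}(i) instead, and no rescaling is needed.

Consider the morphism
$$V=\prod_aY_a^{I_a}\to Y\times_EX$$
that sends one coordinate in each block to $Y_a$ and applies $u_a$ to the other $n_a$ coordinates. Composing the push-forward with a homomorphism given by Theorem \ref{functhm}, we get a functional $\rho_V$ on $\CH_m(V_{\overline K})$. By (a), it kills every cycle defined over $K$ on which some coordinate is equal to $o$. The product $\Delta\subset V$ of the small diagonals maps to the graph of $\prod_a\delta_a$, which transforms $\phi\wedge\beta$ into a nonzero multiple of the product of the traces in (b). So we can choose $\lambda$ in such a way that $c=\rho_V(\Delta)\ne0$. For the curves of Proposition \ref{toric} we define $R$ using the product of the given smooth models. Then the resulting form generates $\Omega^n_{R/\OO}$, where $n=\sum_an_a$, and we can make $c=1$.

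Let $A=\prod_aJ(Y_a)$, where $Y_a$ is embedded into $J(Y_a)$ by means of $o$. Let $L_a\in\CH^1(A\times Y_a)$ be the pull-back of the class of the Poincar\'e bundle on $J(Y_a)\times Y_a$, trivialized along $o$. It is additive in the first variable. Its restriction to $Y_b\times Y_a$ is zero for $b\ne a$, and for $b=a$ it is
$$[x=x']-[x=o]-[x'=o].$$
The exterior product of $M$ such classes, with $L_a$ in the positions $i\in I_a$, is a correspondence $\Pi:\CH_m(A^M)\to\CH_m(V_{\overline K})$. We set $\rho=\rho_V\circ\Pi\circ\operatorname{sp}$.

Modulo algebraic equivalence, $\operatorname{sp}(k_*[C^m])$ is the sum of the cycles $k_*[Y_{b(1)}\times\ldots\times Y_{b(m)}]$ over all maps $b$ from $\{1,\ldots,m\}$ to itself. If $a$ is not in the image of $b$, then the factors $L_a$ of $\Pi$ vanish on this cycle. If $b=\sigma^{-1}$ is a permutation, then by additivity $\Pi$ sends this cycle to
$$\Bigl(\prod_a\prod_{i\in I_a}k_{i,\sigma(a)}\Bigr)\,Z_1\times\ldots\times Z_m.$$
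Here $Z_a$ is the push-forward from $Y_a\times Y_a^{I_a}$ to $Y_a^{I_a}$ of
$$\prod_{i\in I_a}\bigl([x=x_i]-[x=o]-[x_i=o]\bigr).$$
Since $[x=o]^2=0$ and $|I_a|\ge2$, the cycle $Z_a$ is the sum of the small diagonal and of cycles defined over $K$ on which some coordinate is equal to $o$. Hence, $\rho_V(Z_1\times\ldots\times Z_m)=c$, and \eqref{keyeq} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Fix positive integers $n_1,\ldots,n_m$ with sum $\le n$, and take the test curves of Proposition \ref{plane}. Their total genus is $\sum_an_a(n_a+1)/2\le g$, so $C$ specializes to them. (For $g\ge n(2n+3)^n$ one can use those of Proposition \ref{toric} instead.) Let $\rho'$ be the composition of $\rho$ with the push-forward by the diagonal map $J\to J^M$, extended by zero to cycles of dimension $\ne m$. Taking $k_{ij}=k_j$ in \eqref{keyeq}, we get
$$\rho'\bigl([k_1]_*[C]*\ldots*[k_m]_*[C]\bigr)=c\sum_{\sigma\in S_m}\prod_ak_{\sigma(a)}^{n_a+1}.$$
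Let us compare the coefficients of these polynomials in $k_1,\ldots,k_m$. We find that $\rho'$ is nonzero on $[C]_{n_1-1}*\ldots*[C]_{n_m-1}$ and vanishes on every other Pontryagin monomial in the classes $[C]_s$. The empty monomial is detected by the degree of $0$-cycles. Therefore, the Pontryagin monomials with $\sum_an_a\le n$ are linearly independent in $\CH(J)_\ell$. It remains to apply $S$.

(ii) The curve $C$ specializes to the test curve of order $d-2$ from Proposition \ref{plane}. So the same argument with $m=1$ shows that $p_{d-2}\ne0$ in $\CH(J)_\ell$. By \cite[Thm.~0.2 and \S3]{P2}, for $n\ge2$ one has
$$[C]_0*(p_2p_n)=\binom{n+2}{2}p_{n+1}-q_1p_n-q_{n-1}p_2.$$
The classes $q_i$ with $i\ge1$ vanish in $\CH(J)_\ell$. Hence, the vanishing of $p_n$ in this ring implies that of $p_{n+1}$. It follows that $p_n\ne0$ for $2\le n\le d-2$. The class $p_1$ is nonzero, since $-p_1$ is the class of the theta divisor. Finally, $C$ has a pencil of degree $d-1$, so by the theorem of Colombo and van Geemen \cite{CG} the classes $p_n$ with $n\ge d-1$ are algebraically trivial.
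\end{proof}

\begin{proof}[Proof of Theorem \ref{diag}]
It suffices to treat the images in $J^n$. Let $\pi_0=\{I_1,\ldots,I_m\}$ be a partition with no one-element block. Take the test curves of Proposition \ref{toric} of orders $n_a=|I_a|-1$. Their total genus is at most $n(2n+1)^{n-1}\le g$. Thus, Proposition \ref{formula} gives a functional $\rho$ with $c=1$, which we extend by zero to cycles of dimension $\ne m$.

Let $\pi$ be a partition with $m$ blocks. The image of $\Gamma_\pi$ is an alternating sum of cycles $k_*[C^m]$. In one term, which has sign $+$, the matrix $k$ is the incidence matrix of $\pi$. In all the other terms $k$ has a zero row, so they are killed by $\rho$. By \eqref{keyeq}, the value of $\rho$ on the first term is $1$ if $\pi=\pi_0$ and is $0$ otherwise. Thus, the cycles $\Gamma_\pi$ admit a dual system of functionals $\bCH(J^n)\to\Z_\ell$. Reducing these functionals modulo $\ell$, we get the assertion.
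\end{proof}

\end{document}
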